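# Quadratic manifolds with dim ≥ codim + 7 are complete intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^{n+c}$ be a smooth nondegenerate complex $n$-fold cut out by quadrics. Ionescu and Russo proved that $X$ is a complete intersection if $n\ge 2c+1$. We prove that $n\ge c+7$ suffices. The constant is sharp: for $n=c+6$ the only exception is the Cayley plane. We also classify all such $X$ with $n\ge 2c-2$. In particular, the elevenfold left open in Watanabe's classification for $n=2c-1$ does not exist.

## 1. Introduction

A *quadratic manifold* is a smooth, irreducible, nondegenerate complex projective variety $X\subsetneq\mathbb P^N$ that is scheme-theoretically an intersection of quadrics. Put $n=\dim X$ and $c=N-n$. Three examples that are not complete intersections are:

- the Grassmannian $\mathrm{Gr}(2,5)\subset\mathbb P^9$, with $(n,c)=(6,3)$;
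- the spinor variety $\mathbb S^{10}\subset\mathbb P^{15}$, with $(n,c)=(10,5)$;
- the Cayley plane $E_6/P_1\subset\mathbb P^{26}$, with $(n,c)=(16,10)$.

### Previous results

Improving a theorem of Landsberg [Lan], Ionescu and Russo [IR] proved Hartshorne's conjecture for quadratic manifolds: if $n\ge 2c+1$, then $X$ is a complete intersection. They also showed that $\mathrm{Gr}(2,5)$ and $\mathbb S^{10}$ are the only exceptions with $n=2c$.

Watanabe [Wa] treated $n=2c-1$. His list consists of $\mathbb P^1\times\mathbb P^2$, the hyperplane sections of $\mathrm{Gr}(2,5)$ and $\mathbb S^{10}$, and a hypothetical Fano elevenfold in $\mathbb P^{17}$, whose existence he left open. To my knowledge, these are the best previous results.

### New results

Our main theorem lowers the coefficient of $c$ from two to one, with the optimal constant.

**Theorem A.** *A quadratic manifold with $n\ge c+6$ is a complete intersection or the Cayley plane. In particular, every quadratic manifold with $n\ge c+7$ is a complete intersection.*

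Write $\operatorname{Sec}X$ for the secant variety.

**Theorem B.** *A quadratic manifold with $n\ge c+5$ and $\operatorname{Sec}X=\mathbb P^N$ is a complete intersection or $\mathbb S^{10}$.*

**Theorem C.** *The quadratic manifolds with $n\ge 2c-2$ that are not complete intersections are exactly the following.*

1. *For $n=2c$: $\mathrm{Gr}(2,5)$ and $\mathbb S^{10}$.*
2. *For $n=2c-1$: $\mathbb P^1\times\mathbb P^2\subset\mathbb P^5$, and the smooth hyperplane sections of $\mathrm{Gr}(2,5)$ and $\mathbb S^{10}$.*
3. *For $n=2c-2$:*
   - *the cubic scroll in $\mathbb P^4$, and $\mathbb P^1\times\mathbb P^3\subset\mathbb P^7$;*
   - *the smooth codimension-two linear sections of $\mathrm{Gr}(2,5)$ and $\mathbb S^{10}$;*
   - *the smooth quadric sections of the cones, with vertex a point, over $\mathrm{Gr}(2,5)$ and $\mathbb S^{10}$.*

Part 1 is from [IR]. Part 2 is Watanabe's theorem with its open case eliminated. Part 3 is new. All three theorems rest on the following criterion, in which $b_i$ denotes the $i$-th Betti number of $X$.

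**Theorem D.** *A quadratic manifold with $n\ge c+4$ and $b_2=b_4=b_6=b_8=1$ is a complete intersection.*

### Method

We study the quadrics that contain $X$ and are singular at some point of $X$. Their singular loci cut out on $X$ a family of complete intersections. Over a complete curve, the tangent bundle of the total space can be computed in two ways. This forces a relation among the Chern classes of $X$. Bogomolov's inequality then shows that the variety of lines through a general point is a complete intersection.

The reduction to lines is due to [IR]. Fedorov [Fe] recently obtained a bound of the same additive shape for dual defective varieties. His treatment of varieties with smooth dual also compares two computations of a Chern character, on the conormal variety, and combines this with Barth's theorem and the variety of lines. We use no result of [Fe].

## 2. Preliminaries

Cohomology has rational coefficients, and projective bundles parametrize lines. We often omit pullbacks. For a class $\mathcal E$ in K-theory put $p_i(\mathcal E)=i!\operatorname{ch}_i(\mathcal E)$, the $i$-th power sum of its Chern roots.

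Throughout, $X\subset\mathbb P^N=\mathbb P(V)$ is a quadratic manifold with hyperplane class $H$. Put
$$k=n-c,\qquad W=H^0(\mathcal I_X(2)),\qquad A=N_{X/\mathbb P^N}(-H),\qquad E=A^*(H).$$
Then $A=(V\otimes\mathcal O_X)/\hat T$, where $\hat T$ is the bundle of affine tangent spaces. In K-theory,
$$T_X=V(H)-1-A(H).\tag{1}$$

We regard $Q\in W$ as a symmetric bilinear form. It defines the section $x\mapsto Q(x,\cdot)$ of the subbundle $E\subset V^*(H)$, with zero scheme $X\cap\mathbb P(\ker Q)$. These sections generate $E=N^*_{X/\mathbb P^N}(2H)$. Since $X$ is nondegenerate, $W\to H^0(E)$ is injective.

When $b_{2i}=1$, we write $p_i(A)=a_iH^i$.

We use the following known results.

**(R1)** (Barth–Larsen [Ba, Lar].) A smooth $n$-fold in $\mathbb P^m$ has the Betti numbers of $\mathbb P^m$ in degrees $\le 2n-m$. If $2n-m\ge2$, its Picard group is $\mathbb ZH$.

For $k\ge 2$ we can therefore write $c_1(E)=eH$ with an integer $e\ge0$. Then
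$$a_1=c-e,\qquad -K_X=(k+1+e)H.$$

**(R2)** ([IR, Theorems 2.4 and 3.8].) Let $k\ge2$ and let $x\in X$ be general. The scheme $\mathcal L_x\subset\mathbb P(T_xX)=\mathbb P^{n-1}$ of lines through $x$ is nonempty and smooth, of pure dimension $k-1+e$. It is scheme-theoretically cut out by $c$ linearly independent quadrics. It is a complete intersection if and only if $X$ is.

**(R3)** ([IR, Theorem 3.9].) If $(n,c)=(10,5)$ and $X$ is not a complete intersection, then $X=\mathbb S^{10}$.

**(R4)** (Zak [Za, II.2.15 and IV.4.7].) If $\operatorname{Sec}X\ne\mathbb P^N$, then $N\ge\frac32n+2$. If moreover $(n,N)=(16,26)$, then $X$ is the Cayley plane.

**(R5)** (Russo [Ru, §1 and Theorem 2.3(4)].) Put $\delta=2n+1-\dim\operatorname{Sec}X$. For general $o\in\operatorname{Sec}X$, the secant lines through $o$ sweep out a cone $C_o$ of pure dimension $\delta+1$. If $\delta\ge3$ and the entry locus $C_o\cap X$ is a quadric of dimension $\delta$, then $\mathcal L_x$ is irreducible of dimension $(n+\delta)/2-2$, and $\operatorname{Sec}\mathcal L_x=\mathbb P^{n-1}$.

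**(R6)** Let $F$ be a projective manifold of dimension $f\ge4$, embedded with codimension $\gamma$ by a complete linear system $|H|$.

- (Kobayashi–Ochiai [KO].) If $-K_F=iH$ with $i>0$, then $i\le f+1$. For $i=f+1$ the manifold $F$ is linear, and for $i=f$ it is a quadric.
- (Fujita [Fu].) If $-K_F=(f-1)H$, then $\deg F=\gamma+2$. If in addition $f\ge7$, then $F$ is a cubic or a complete intersection of two quadrics. Any $F$ with $\gamma=3$ and degree $5$ is a linear section of $\mathrm{Gr}(2,5)$.
- (Mukai [Mu]; see also [BKM].) Suppose $\operatorname{Pic}F=\mathbb ZH$ and $-K_F=(f-2)H$. If $\gamma=4$ and $f\ge6$, then $f=6$ and $F$ is a quadric section of the cone over $\mathrm{Gr}(2,5)$. If $\gamma=5$, then $F$ is a linear section of $\mathbb S^{10}$.

The next lemma is standard. Part (c) is a special case of Netsvetaev's criterion [Ne].

**Lemma 1.**

(a) *If $c_1(E)=0$, then $X$ is a complete intersection.*

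(b) *If $X$ is set-theoretically cut out by $m$ hypersurfaces, then $b_i=b_i(\mathbb P^N)$ for $i<N-m$.*

(c) *If $X$ is scheme-theoretically cut out by $m\le n$ quadrics and $3(m-c)<n$, then $X$ is a complete intersection.*

*Proof.* (a) A globally generated bundle with $c_1=0$ is trivial. Hence $\dim W\le h^0(E)=c$.

(b) The complement $\Omega=\mathbb P^N\setminus X$ is a union of $m$ affine open sets. Thus $H^j(\Omega)=0$ for $j\ge N+m$, and by duality $H^j_c(\Omega)=0$ for $j\le N-m$. The exact sequence of the pair gives the claim.

(c) The kernel $\mathcal K$ of $\mathcal O^m\to E$ has rank $m-c$, and $2(m-c)<N-m$. By (b), its total Chern class is a polynomial in $H$. So is that of $E$, its inverse. The product of these polynomials has degree at most $m\le n$ and equals $1$ in $H^*(X)$. Hence both are constant, and (a) applies. ∎

## 3. Quadrics singular at a point of $X$

In this section $k\ge4$ and $X$ is not a complete intersection, so $\dim W>c$. Let
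$$P=\{(x,[Q])\in X\times\mathbb P(W): x\in\mathbb P(\ker Q)\}.$$
This is the zero scheme of the tautological section of $E\boxtimes\mathcal O(1)$. It is also the projective bundle over $X$ associated with $\ker(W\otimes\mathcal O\to E)$. Hence it is smooth and irreducible, of codimension $c$.

Let $\Delta\subset\mathbb P(W)$ be the image of $P$. Write $u$ for its codimension and $d$ for its degree. The scheme-theoretic fibre of $P$ over $[Q]$ is $X\cap\mathbb P(\ker Q)\ne X$, so $\dim\Delta\ge1$. The general fibre is smooth of pure dimension $k+u$.

**Lemma 2.** *Let $[Q]\in\Delta$ be general, $U=\ker Q$ and $\Lambda=X\cap\mathbb P(U)$. Then $\dim U=k+2u+1$, and the restriction map $W\to S^2U^*$ has rank $u$. Thus $\Lambda$ is a complete intersection of $u$ quadrics in $\mathbb P(U)$.*

*Proof.* The rank of a quadric is constant on $\Delta$ near $[Q]$. Let $Q_s$ be an arc through $Q$ in the affine cone over $\Delta$. Any $y\in U$ extends to an arc $y_s\in\ker Q_s$. Differentiating $Q_s(y_s,y')=0$ gives $\dot Q(y,y')=0$ for all $y'\in U$.

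So the tangent space of the cone, which has codimension $u$ in $W$, restricts to zero on $U$. If $v$ is the codimension of $\Lambda$ in $\mathbb P(U)$, it follows that
$$v\le\operatorname{rank}(W\to S^2U^*)\le u.$$

The normal bundle of $\Lambda$ in $P$ is trivial. By adjunction,
$$K_\Lambda=(K_X+c_1(E))|_\Lambda=-(k+1)H.$$
Since $\dim U=k+u+v+1$, we get $c_1(N_{\Lambda/\mathbb P(U)})=(u+v)H$. The globally generated bundle $N^*_{\Lambda/\mathbb P(U)}(2H)$ therefore has first Chern class $(v-u)H$. As $\dim\Lambda>0$, this forces $v\ge u$. ∎

Choose a general linear subspace $\Pi\cong\mathbb P^{u+1}$ of $\mathbb P(W)$. By Bertini's theorems, $\Sigma=P\cap(X\times\Pi)$ is smooth and irreducible of dimension $k+u+1$.

Let $C$ be the normalization of the curve $\Delta\cap\Pi$, and let $g$ be its genus. Let $M$ be the pullback to $C$ of the hyperplane class of $\Pi$, so that $\deg M=d$. The map $\Sigma\to\Pi$ factors through $C$, and $\Sigma$ embeds in $X\times C$.

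On $C$ define
$$\mathcal U=\ker\big(V\otimes\mathcal O_C\to V^*\otimes\mathcal O_C(M)\big),\qquad \mathcal B=\operatorname{im}\big(W\otimes\mathcal O_C\to S^2\mathcal U^*\big),$$
where the first map is the tautological quadric. Since $C$ is a smooth curve, $\mathcal U$ is a subbundle and $\mathcal B$ is locally free. By Lemma 2, their ranks are $k+2u+1$ and $u$.

The next lemma extends the complete intersection structure across all special fibres.

**Lemma 3.** *The variety $\Sigma$ is the zero scheme in $\mathbb P(\mathcal U)$ of the natural section of $\mathcal B^*(2H)$.*

*Proof.* This zero scheme is $\Sigma'=\mathbb P(\mathcal U)\cap(X\times C)$. It agrees with $\Sigma$ over a dense open subset of $C$. Being locally defined by $u$ equations, it has all components of dimension at least $k+u+1$.

Every fibre of $\Sigma'\to C$ lies in some $X\cap\mathbb P(\ker Q)$ with $[Q]\in\Pi$. The latter is a fibre of the nonconstant map $\Sigma\to\Pi$, so it has dimension at most $k+u$. Thus every component of $\Sigma'$ dominates $C$.

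It follows that $\Sigma'$ is an irreducible, generically reduced local complete intersection. Hence it is reduced and equals $\Sigma$. ∎

**Proposition 4.**

(a) *If $b_2=b_4=1$, then $a_2=u$ and $2g-2=\frac12(a_1-u-4)d$.*

(b) *If $b_2=b_4=b_6=b_8=1$, then $a_3=a_1$.*

*Proof.* We have two descriptions of $\Sigma$ as a smooth zero scheme of the expected codimension, one in $X\times\Pi$ and one in $\mathbb P(\mathcal U)$. In the K-theory of $\Sigma$ they give
$$T_X+T_\Pi-E(M)=T_\Sigma=T_C+\mathcal U(H)-1-\mathcal B^*(2H).$$
Put $\mathcal N=T_\Pi-T_C$, a class of rank $u$ on $C$. Substituting (1) and twisting by $-H$, we obtain
$$A+A^*(M)=(V-\mathcal U)+\mathcal B^*(H)+\mathcal N(-H).\tag{2}$$

Put $\beta=\deg\mathcal B^*$ and $\nu=\deg\mathcal N=(u+2)d+2g-2$. A class pulled back from $C$ has $p_i=0$ for $i\ge2$, and $M^2=0$. Applying $p_i$ to (2) for $i=2$ or $4$ therefore gives
$$2p_i(A)-i\,p_{i-1}(A)\,M=2uH^i+iH^{i-1}\big(c_1(\mathcal B^*)-c_1(\mathcal N)\big).$$

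Suppose $b_{2i-2}=b_{2i}=1$. Restricting to a general fibre $\Lambda$, of dimension $k+u\ge i$, gives $a_i=u$. The terms in $H^i$ then cancel. Multiply what remains by $H^{k+u+1-i}$ and integrate over $\Sigma$. This gives
$$a_{i-1}\,d=\nu-\beta.\tag{3}$$
The right side does not depend on $i$, which proves (b).

For (a), we have already shown $a_2=u$. Applying $p_3$ to (2) gives
$$3p_2(A)M=3H^2\big(c_1(\mathcal B^*)+c_1(\mathcal N)\big),$$
so $ud=\beta+\nu$. Adding (3) for $i=2$ yields $2\nu=(a_1+u)d$, which is the stated formula for $g$. ∎

For example, $(a_1,u,d,g)$ equals $(3,1,2,0)$ for $\mathbb S^{10}$ and $(5,1,3,1)$ for the Cayley plane. Part (b) does not apply to them, because they have $b_6=2$ and $b_8=2$ respectively.

## 4. Proof of Theorem D

**Lemma 5.** *Let $Y$ be a connected projective manifold of dimension $m\ge2$ with an ample divisor $h$. Let $\mathcal A$ be a vector bundle such that $\mathcal A$ and $\mathcal A^*(h)$ are globally generated. If*
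$$p_2(\mathcal A)\,h^{m-2}=c_1(\mathcal A)\,h^{m-1},$$
*then $\mathcal A\cong\mathcal O(h)^{\oplus a}\oplus\mathcal O^{\oplus b}$ for some $a,b\ge0$.*

*Proof.* Let $\mathcal A_j$ be the Harder–Narasimhan factors of $\mathcal A$ with respect to $h$, of ranks $r_j$. Put
$$\mu_j=\frac{c_1(\mathcal A_j)h^{m-1}}{r_jh^m}.$$
Since $\mathcal A$ is a quotient of a trivial bundle and a subbundle of a sum of copies of $\mathcal O(h)$, we have $0\le\mu_j\le1$.

Bogomolov's inequality for semistable torsion-free sheaves [HL, Theorem 7.3.1], followed by the Hodge index theorem, gives
$$p_2(\mathcal A_j)h^{m-2}\le\frac{c_1(\mathcal A_j)^2h^{m-2}}{r_j}\le r_j\mu_j^2h^m\le r_j\mu_jh^m=c_1(\mathcal A_j)h^{m-1}.$$
By hypothesis, the sum of these inequalities is an equality. So every $\mu_j$ is $0$ or $1$. Hence there is an exact sequence $0\to\mathcal A_+\to\mathcal A\to\mathcal A_-\to0$ whose outer terms, if nonzero, are torsion-free with $\mu=1$ and $\mu=0$.

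Let $b$ be the rank of $\mathcal A_-$. Choose $b$ generically independent global sections of it. The resulting map $\mathcal O^{\oplus b}\to\mathcal A_-\subset\mathcal A_-^{**}$ has a determinant of degree zero, so it is an isomorphism in codimension one. By reflexivity it is an isomorphism. Thus $\mathcal A_-\cong\mathcal O^{\oplus b}$.

The sequence splits because $\mathcal A$ is globally generated. Finally, $\mathcal A_+^*(h)$ is a globally generated bundle of degree zero, hence trivial. ∎

*Proof of Theorem D.* Suppose $X$ is not a complete intersection. By Proposition 4, $a_3=a_1$.

Let $x\in X$ be general and let $Y$ be a connected component of $\mathcal L_x\subset\mathbb P^{n-1}$. By (R2), $Y$ has dimension $k-1+e$ and codimension $c-e$. Let $h$ be its hyperplane class, and put
$$A'=N_{Y/\mathbb P^{n-1}}(-h),\qquad E'=(A')^*(h).$$
Both bundles are globally generated, and $E'$ is generated by $c$ sections.

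*Step 1: $A'$ as a direct image.* Let $\rho\colon\mathbb P(\mathcal O\oplus\mathcal O(-h))\to Y$ be the universal line, with its evaluation map to $X$. For $y\in Y$ let $\ell_y$ be the corresponding line. Let $\Theta_y\subset\hat T_x$ be the preimage of the affine tangent space of $Y$ at $y$. It has dimension $\dim Y+2$.

The space $\Theta_y$ is the affine tangent space, along $\ell_y\setminus\{x\}$, of the cone over $Y$ with vertex $x$. That cone lies in $X$. Hence $\Theta_y\subset H^0(\ell_y,\hat T)\subset V$.

Every line through $x$ is free, and $\hat T$ is an extension of $T_X(-H)$ by $\mathcal O(-H)$. So $H^1(\ell_y,\hat T)=0$ and
$$h^0(\ell_y,\hat T)=n+1-a_1=\dim Y+2.$$
Therefore $\rho_*\hat T=\Theta$, $\rho_*A=V/\Theta$ and $R^1\rho_*A=0$. Since $A'=\hat T_x/\Theta$, we obtain $\rho_!A=A'+c$ in K-theory.

*Step 2: $A'$ splits.* Put $\alpha=(a_2+a_1)/2$ and $\alpha'=(a_2-a_1)/2$. Because $a_3=a_1$, the Chern character of $A$ agrees up to degree three with that of the rational K-class
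$$\alpha\,\mathcal O(H)+\alpha'\,\mathcal O(-H)+(c-\alpha-\alpha')\,\mathcal O.$$
We have $\rho_!\mathcal O(H)=1+\mathcal O(h)$, $\rho_!\mathcal O=1$ and $\rho_!\mathcal O(-H)=0$. By Grothendieck–Riemann–Roch,
$$c_1(A')=\alpha h,\qquad p_2(A')=\alpha h^2.$$
Lemma 5 applies to $A'$ and gives $E'\cong\mathcal O^{\oplus a}\oplus\mathcal O(h)^{\oplus b}$.

*Step 3: conclusion.* The kernel of $\mathcal O^{\oplus c}\to E'$ has rank $e<\dim Y$ and total Chern class $(1+h)^{-b}$. If $b>0$, this class is nonzero in degree $\dim Y$, which is impossible. So $E'$ is trivial.

We can therefore choose $c-e$ of the quadrics defining $\mathcal L_x$ that generate the conormal bundle of $Y$ everywhere. By Nakayama's lemma, $Y$ is a connected component of their zero scheme. That zero scheme is connected, since $c-e<n-1$, and it contains $\mathcal L_x$. Thus $\mathcal L_x=Y$ is a complete intersection. By (R2) so is $X$, a contradiction. ∎

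## 5. The map defined by the quadrics

In this section $k\ge2$, $\operatorname{Sec}X=\mathbb P^N$, and $X$ is not a complete intersection. In particular $e\ge1$.

Let $\widetilde{\mathbb P}\subset\mathbb P^N\times\mathbb P(W^*)$ be the blow-up of $\mathbb P^N$ along $X$, with exceptional divisor $D=\mathbb P(E^*)$. The second projection $\varphi$ is given by the divisor $L=2H-D$. Let $z\ge1$ be the dimension of its image, and put $f=N-z$. Secant lines not contained in $X$ are contracted, so $f\ge1$.

A general choice of $z+1$ members of $W$ generates $\mathcal O(L)$, and hence cuts out $X$ scheme-theoretically. By Lemma 1(b),
$$b_i=b_i(\mathbb P^N)\quad\text{for }i\le f-2.\tag{4}$$

Let $F$ be a connected component of a general fibre of $\varphi$. It is smooth of dimension $f$, it embeds in $\mathbb P^N$, and $D|_F=2H$. Therefore
$$-K_F=\big((N+1)H-(c-1)D\big)|_F=(k+3)H.$$
By (R6) we can write
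$$f=k+2+t,\qquad t\ge0.$$
Then $z+1=2c-1-t$.

**Proposition 6.** *Assume that $t\le1$, or that $t=2$ and $f\ge7$. Then:*

(a) $c=2e+t+1$.

(b) $f\le7$.

(c) *If $f\ge6$, then $p_2(E)=0$. If in addition $t=0$, then $c=5$.*

*Proof.* *Step 1: the general fibre.* By (R6), $F$ is a complete intersection of $t$ quadrics or a cubic hypersurface.

Suppose it is a cubic. The restriction of $W$ to $F$ is one-dimensional, and no quadric of the span $\langle F\rangle=\mathbb P^{f+1}$ contains $F$. So the restriction of $W$ to $\langle F\rangle$ is one-dimensional, and $\varphi$ contracts $\langle F\rangle$. This is impossible, since the fibre containing $F$ has dimension $f$.

*Step 2: a one-parameter family.* Let $R\subset\widetilde{\mathbb P}$ be the intersection of $z-1$ general members of the linear system defining $\varphi$. Then $R$ is smooth and irreducible, and $G=R\cap D$ is a smooth divisor in $R$.

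Let $\pi\colon R\to\Gamma$ be the Stein factorization of $\varphi|_R$. Here $\Gamma$ is a smooth curve, $L$ comes from an ample divisor on $\Gamma$, and $H$ is relatively very ample. We claim that $R$ is the zero scheme of a section of $\mathcal G^*(2H)$ in $\mathbb P(\mathcal F)$, for bundles $\mathcal F,\mathcal G$ on $\Gamma$ of ranks $f+t+1$ and $t$.

The map $\pi$ is flat, and $K_R=-(k+3)H$ modulo a pullback from $\Gamma$. So every fibre $F_0$ is Gorenstein with dualizing sheaf $\mathcal O(-k-3)$. Relative Kodaira vanishing and base change give
$$H^i(F_0,\mathcal O(j))=0\quad\text{for }i>0,\ j>-k-3.$$
By duality, the same vanishing holds for $i<f$ and $j<0$. Hence $\bigoplus_jH^0(F_0,\mathcal O(j))$ is a Gorenstein graded ring, and its Hilbert function is that of the general fibre.

Its quotient by $f+1$ general linear forms is an Artinian Gorenstein algebra with Hilbert function $(1)$, $(1,1)$ or $(1,2,1)$. Such an algebra is $\mathbb C$, $\mathbb C[x]/(x^2)$ or $\mathbb C[x,y]/(x^2,y^2)$. So the section ring of every fibre is generated in degree one and is a complete intersection of $t$ quadrics. The claim follows with
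$$\mathcal F^*=\pi_*\mathcal O(H),\qquad \mathcal G=\ker\big(S^2\mathcal F^*\to\pi_*\mathcal O(2H)\big).$$

*Step 3: two computations of $T_G$.* We have $T_{D/X}=E^*(L)-1$. The inclusions $G\subset D$ and $G\subset R\subset\mathbb P(\mathcal F)$ give
$$T_G=T_X+E^*(L)-1-(z-1)\mathcal O(L),$$
$$T_G=T_\Gamma+\mathcal F(H)-1-\mathcal G^*(2H)-\mathcal O(2H-L).$$
Using (1) and $A(H)=E^*(2H)$, we obtain
$$E^*\cdot\big(\mathcal O(2H)-\mathcal O(L)\big)=(V-\mathcal F)(H)+\big(\mathcal G^*+\mathcal O(-L)\big)(2H)+\xi,\tag{5}$$
where $\xi$ is pulled back from $\Gamma$. The class $V-\mathcal F$ has rank $2r$, where $r=c-1-t$.

Put $s=\min\{3,\lfloor f/2\rfloor-1\}\ge1$. By (4), $\operatorname{ch}(E^*)$ agrees up to degree $s$ with a polynomial
$$\epsilon(H)=\sum_{i=0}^s\epsilon_i\frac{H^i}{i!},\qquad \epsilon_1=-e.$$
On $G$ we have $L^2=0$, and the second factor on the left of (5) has rank zero. So, in degrees at most $s+1$, (5) gives
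$$\epsilon(H)\big(\exp(2H)-1-L\big)=(2r+\lambda_1L)\exp(H)+(t+1+\lambda_2L)\exp(2H)-(2r+t+1)+\lambda_0L$$
for some rational numbers $\lambda_0,\lambda_1,\lambda_2$. If $t=0$, then $\mathcal G=0$ and $\lambda_2=-1$.

For $1\le i\le s+1$, the classes $H^i$ and $H^{i-1}L$ are linearly independent on $G$. Indeed, $s+1\le f-1$, so on a general fibre $F\cap D$ the first is nonzero and the second vanishes. The second is nonzero on $G$ because $H^{f-1}L\cdot G>0$. We may therefore compare coefficients.

The terms without $L$ give
$$\epsilon(H)\equiv t+1+\frac{2r}{1+\exp(H)}\equiv c-\frac r2H+\frac r{24}H^3\pmod{H^{s+1}}.\tag{6}$$
The terms with $L$ give
$$-\epsilon_i=\lambda_1+2^i\lambda_2\qquad(1\le i\le s).\tag{7}$$

By (6), $r=2e>0$. This is (a).

If $f\ge6$, then $s\ge2$ and (6) gives $\epsilon_2=0$. Then (7) gives $\lambda_1=r$ and $\lambda_2=-r/4$. For $t=0$ this forces $r=4$, so $c=5$. This is (c).

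If $f\ge8$, then $s=3$. Now (6) gives $\epsilon_3=r/4$, while (7) gives $\epsilon_3=r$. This contradicts $r>0$ and proves (b). ∎

*Proof of Theorem B.* Suppose $k\ge5$ and $X$ is not a complete intersection. By Theorem D and (4), $f\le9$. Since $f=k+2+t$, we have $f\ge7$ and $t\le2$. Proposition 6(b) gives $f=7$, so $k=5$ and $t=0$. Part (c) gives $c=5$. By (R3), $X=\mathbb S^{10}$. ∎

## 6. Proof of Theorem A

Suppose $k\ge6$ and $X$ is not a complete intersection. By Theorem B, $\operatorname{Sec}X$ has codimension $\sigma\ge1$.

A general projection embeds $X$ in $\mathbb P^{N-\sigma}$. By (R1), $b_i=b_i(\mathbb P^N)$ for $i\le k+\sigma$. Theorem D forces $k+\sigma\le7$. Hence
$$k=6,\qquad \sigma=1,\qquad \delta=2n+1-(N-1)=8.$$
This already proves the assertion for $n\ge c+7$.

Consider the morphism $\psi\colon\operatorname{Sec}X\setminus X\to\mathbb P(W^*)$ defined by $W$. Let $q$ be the dimension of its general fibre, so that its image has dimension $N-1-q$. Then $X$ is set-theoretically cut out by $N-q$ general members of $W$ together with the equation of $\operatorname{Sec}X$. By Lemma 1(b), $b_i=b_i(\mathbb P^N)$ for $i\le q-2$. Theorem D gives $q\le9$.

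Let $o\in\operatorname{Sec}X$ be general. By generic smoothness, exactly one irreducible component of the fibre of $\psi$ passes through $o$. Call its closure $F_o$. Every secant line through $o$ is contracted by $\psi$, so the nine-dimensional cone $C_o$ lies in $F_o$. Hence $F_o=C_o$.

The same holds at a general point $o'$ of $F_o$, and $F_{o'}=F_o$. Thus $F_o$ is a cone with vertex at each of its general points, so it is a linear space $\mathbb P^9$. The restriction of $W$ to $F_o$ is one-dimensional. Therefore the entry locus $C_o\cap X$ is a quadric of dimension $8$.

By (R5) and (R2), $\mathcal L_x\subset\mathbb P^{n-1}$ is a quadratic manifold of dimension $n/2+2$ and codimension $n/2-3$. Its secant variety is $\mathbb P^{n-1}$, and it is not a complete intersection. Its dimension exceeds its codimension by $5$, so Theorem B gives $\mathcal L_x=\mathbb S^{10}$.

Hence $n=16$ and $N=26$. By (R4), $X$ is the Cayley plane. ∎

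## 7. Proof of Theorem C

The listed varieties are cut out by quadrics and have degree less than $2^c$. So none of them is a complete intersection.

Conversely, suppose $n\ge2c-2$ and $X$ is not a complete intersection. Then $c\ge2$, so $n\ge c$. A quadratic manifold with $n\ge c-1$ is projectively normal ([BEL]; see [IR, §3]). In particular, $X$ is linearly normal.

**The case $c=2$.** Here $X$ is properly contained in a complete intersection of two quadrics, so it has degree $3$. By the classification of varieties of minimal degree, it is the cubic scroll or $\mathbb P^1\times\mathbb P^2$.

**The case $(n,c)=(4,3)$.** Lemma 1(c) gives $\dim W\ge5$. Restriction of $W$ to a general $\mathbb P^3$ is injective, because the positive-dimensional general linear sections of $X$ are irreducible and nondegenerate.

The points of $X\cap\mathbb P^3$ are in linearly general position. They therefore impose at least $\min\{\deg X,7\}$ conditions on the ten-dimensional space of quadrics. Thus $\deg X\le5$. In degree $4$, the variety has minimal degree and is $\mathbb P^1\times\mathbb P^3$. In degree $5$, it is a linear section of $\mathrm{Gr}(2,5)$ by (R6).

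**The remaining cases.** Now $k\ge2$. By (R4), $\operatorname{Sec}X=\mathbb P^N$, so Section 5 applies. If $c\ge7$, then $k\ge5$, contradicting Theorem B. Hence $c\le6$.

Recall that $X$ is cut out by $m=2c-1-t$ quadrics. If $t\ge2$, then $m\le n$ and
$$3(m-c)\le3c-9<2c-2\le n,$$
contradicting Lemma 1(c). So $t\le1$, and Proposition 6(a) leaves four possibilities:

| $c$ | $e$ | $t$ | $-K_X$ |
|---|---|---|---|
| 3 | 1 | 0 | $(n-1)H$ |
| 4 | 1 | 1 | $(n-2)H$ |
| 5 | 2 | 0 | $(n-2)H$ |
| 6 | 2 | 1 | $(n-3)H$ |

By (R6), the first three rows give, in order, the linear sections of $\mathrm{Gr}(2,5)$, the quadric sections of the cone over $\mathrm{Gr}(2,5)$, and the linear sections of $\mathbb S^{10}$.

In the last row $k\ge4$, while Proposition 6(b) gives $f=k+3\le7$. Hence $n=10$ and $N=16$. In particular, Watanabe's case $(n,c)=(11,6)$ does not occur.

**Identification of the tenfold.** By (4), $b_2=b_4=1$, and Proposition 6(c) gives $p_2(E)=0$. Since $A=E^*(H)$, we find
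$$a_1=c-e=4,\qquad a_2=c-2e=2.$$
Proposition 4(a) gives $u=2$ and $2g-2=-d$, so $d=2$. Thus $\Delta$ is a quadric hypersurface in a hyperplane $\mathbb P(W_0)\subset\mathbb P(W)$. Write $W=W_0\oplus\mathbb CQ_0$.

Let $Q\in W_0$ be general. By Bertini's theorem, $\mathbb P(\ker Q)$ lies in the base locus of $W_0$. Therefore
$$\mathbb P(\ker Q)\cap\{Q_0=0\}\subset\mathbb P(\ker Q)\cap X.$$
The right side is empty because $[Q]\notin\Delta$. So $\mathbb P(\ker Q)$ is empty or a single point off $\{Q_0=0\}$.

Now take two general members $Q,Q'\in W_0$. Their pencil is spanned by two members of $\Delta$. By Lemma 2, these have kernels of dimension at least $9$ in $V=\mathbb C^{17}$, so the two kernels have a nonzero common vector. Hence $Q$ and $Q'$ have the same unique singular point.

It follows that all members of $W_0$ are cones with a fixed vertex $o\notin\{Q_0=0\}$. They define the cone over a subscheme $\overline X\subset\mathbb P^{15}$, and $X$ is the intersection of this cone with $\{Q_0=0\}$.

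Projection from $o$ makes $\{Q_0=0\}$ a flat double cover of $\mathbb P^{15}$. By base change, $X\to\overline X$ is a flat double cover. So $\overline X$ is smooth and irreducible of dimension $10$. It is nondegenerate and cut out by quadrics. It is not a complete intersection, since otherwise $X$ would be one. By (R3), $\overline X=\mathbb S^{10}$. ∎
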